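\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\CP}{\C P}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Positive Bakry--\'Emery curvature on the K3 surface]{Positive Bakry--\'Emery Ricci Curvature on the K3 Surface -- Convex Potentials, Collapse and Gluing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth Riemannian metric and a smooth function $V$ on the K3 surface such that
\[
\Ric+\Hess V>0 .
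\]
Thus K3, which has no metric of positive scalar curvature, carries a smooth RCD$(K,N)$-structure with $K>0$. Connected sums give infinitely many closed simply connected four-manifolds that have positive Bakry--\'Emery Ricci curvature but no metric of nonnegative Ricci curvature. This answers a question of Wei and Wylie in dimension four, the lowest dimension in which the answer can be negative.
\end{abstract}

\maketitle

In what follows, $(M,g,V)$ is a weighted manifold, that is, a smooth Riemannian manifold with a smooth potential $V$ and the measure $m=e^{-V}\mathrm{vol}_g$. Its Laplacian is $L=\Delta-\langle\nabla V,\nabla\cdot\rangle$ and its Bakry--\'Emery tensor \cite{BE} is $\Ric_V=\Ric+\Hess V$. By Bochner's formula,
\[
\Gamma_2(h):=\tfrac12L|\nabla h|^2-\langle\nabla h,\nabla Lh\rangle=|\Hess h|^2+\Ric_V(\nabla h,\nabla h).
\]
Hence $\Ric_V(v,v)$ is the minimum of $\Gamma_2(h)(x)$ over all $h$ with $\nabla h(x)=v$. For closed $M$, the bound $\Ric_V\ge K$ is the RCD$(K,\infty)$-condition for $(M,d_g,m)$. On a boundary with outer unit normal $\nu$ we write $\II=\nabla\nu$ for the second fundamental form and $H=\operatorname{tr}\II-\nu(V)$ for the weighted mean curvature. The boundary is convex if $\II\ge0$.

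Sturm \cite{St1} related two effects of a $\kappa$-convex function $V$. Its gradient flow is Lipschitz with constant $e^{-\kappa t}$, and the weight $e^{-nV}$ raises the lower curvature bound by $n\kappa$. For $\kappa>0$ the second effect is unlimited, while the first forces the space to be contractible. On a closed manifold, convexity of the potential must therefore be traded against Ricci curvature, and one would like to know which manifolds permit this.

If $M$ is closed and $\Ric_V>0$, then $\pi_1(M)$ is finite \cite{Lo}. Wei and Wylie \cite{WW} asked whether $\Ric_V>0$ (or $\ge0$) implies the existence of an unweighted metric with $\Ric>0$ (or $\ge0$). In dimensions two and three, a closed manifold with $\Ric_V>0$ is a spherical space form by geometrization, so it does have $\Ric>0$. We consider dimension four.

\begin{definition*}
\begin{itemize}
\item[(i)] A piece is a compact connected weighted manifold with nonempty boundary and $\Ric_V\ge0$. Isolated orbifold points in the interior are allowed.
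\item[(ii)] Two boundary components fit if they are identified by an isometry under which the potentials differ by a constant, and
\[
\II_1+\II_2\ge0,\qquad H_1+H_2\ge0 .
\]
They fit strictly if both inequalities are strict.
\end{itemize}
\end{definition*}

We shall prove the following.

\begin{theorem*}
The K3 surface admits a smooth metric $g$ and a smooth function $V$ with $\Ric_V>0$.
\end{theorem*}

Such a structure cannot be obtained as a first order deformation of a Ricci-flat metric, because the first variation of $\int(\mathrm{scal}+\Delta V)\,d\mathrm{vol}$ vanishes there. The theorem shows that neither the $\hat A$-genus nor the Seiberg--Witten invariants obstruct positive Bakry--\'Emery curvature in dimension four.

\begin{corollary}
For all $j,k,l\ge0$ the manifold
\[
K3\ \#\ j\,\CP^2\ \#\ k\,\overline{\CP}{}^2\ \#\ l\,(S^2\times S^2)
\]
admits a weighted metric with $\Ric_V>0$. If $j=k=0$ and $l\ge1$, it has no metric of nonnegative scalar curvature. If $j=l=0$, it has no metric of positive scalar curvature.
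\end{corollary}

\begin{proof}
By \cite[Theorem B]{RT}, the existence of a weighted metric with $\Ric_V>0$ is preserved under connected sum with $\CP^2$, $\overline{\CP}{}^2$ and $S^2\times S^2$. A simply connected spin four-manifold with nonzero signature and $\mathrm{scal}\ge0$ has a parallel spinor and is therefore a K3 surface, see \cite{Hi}. A K\"ahler surface with $b^+>1$ has no metric of positive scalar curvature \cite{Wi}.
\end{proof}

\begin{corollary}
\begin{itemize}
\item[(i)] For some finite $N$, the K3 surface carries a smooth metric and measure satisfying RCD$(N-1,N)$.
\item[(ii)] Every closed simply connected smooth four-manifold which is non-spin, or has signature of modulus at most $16$, is homeomorphic to one with $\Ric_V>0$.
\end{itemize}
\end{corollary}

\begin{proof}
By compactness, $\Ric_V-\frac1{N-4}dV\otimes dV>0$ for large $N$, and rescaling gives (i). By the theorems of Rokhlin, Donaldson and Freedman (see \cite{GS}), a manifold as in (ii) is homeomorphic to $K3\,\#\,l(S^2\times S^2)$ or to a connected sum of copies of $\CP^2$, $\overline{\CP}{}^2$ and $S^2\times S^2$. Apply \cite[Theorem B]{RT} to K3 or to $S^4$.
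\end{proof}

\begin{remark*}
The closest earlier results are the following.

Reiser and Tripaldi \cite{RT} proved gluing and surgery theorems for $\Ric_V>0$ and constructed such metrics on all closed simply connected spin five-manifolds. Those manifolds all have positive scalar curvature. Li \cite{Li} constructed such metrics on homotopy spheres and thereby answered the question of Wei and Wylie negatively in higher dimensions. I know of no earlier example in dimension four without positive scalar curvature. The difficulty there lies in the handles of index two. They are attached along circles, and a circle, unlike a higher dimensional sphere, has no Ricci curvature of its own.

Several ingredients below are borrowed. Multiplying a convex function by a large constant is the device of \cite[Lemma 1]{St1}. Spreading positivity by a conformal change goes back to Aubin and Ehrlich \cite{Eh}, and we use it in the form of a time change \cite{St2}. Shrinking the orbits of a Killing field is Cheeger's deformation \cite{Ch}. Weights were used to insert four-dimensional bubbles in \cite{HNW}, and ALG spaces were glued into collapsed elliptic K3 surfaces in \cite{CVZ}. The steps specific to this paper are Lemmas \ref{core}--\ref{handle}.

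We do not settle the existence problem for all simply connected four-manifolds. In particular, $K3\,\#\,K3$ is not covered. Appendix 2 explains why the construction does not reach the elliptic surfaces $E(n)$ with $n\ge3$.
\end{remark*}

\medskip

Write $\zeta=e^{i\pi/3}$, and let $T=\C/\Z[\zeta]$ be the hexagonal torus with a flat metric $g_T$. We use four results from the literature.

\begin{itemize}
\item[(A)] \emph{Gluing} (\cite[Theorem A]{RT}; see also \cite{Ke} and, for $V=0$, \cite{Pe}). If two weighted manifolds with $\Ric_V>0$ fit along a compact boundary component, their union carries a weighted metric with $\Ric_V>0$. It agrees with the given ones outside an arbitrarily small neighbourhood of that component.

\item[(B)] \emph{ALE spaces} (\cite{Kr}, \cite[Chapter 8]{Jo}). For a finite group $G\subset SU(2)$, the minimal resolution of $\C^2/G$ carries a complete Ricci-flat metric whose difference from the flat one has $k$-th derivatives $O(\rho^{-4-k})$, where $\rho$ is the Euclidean radius. For $G=\Z_2$ this is the $U(2)$-invariant Eguchi--Hanson metric.

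\item[(C)] \emph{An ALG space} (\cite[Theorem 1.5]{He}; see also \cite{CVZ}). Consider the rational elliptic surface $x_2^2=x_1^3+s$ with its fibre over $s=\infty$ removed. Over $s\ne0$ it is a flat $T$-bundle. Let $g_0$ be the flat metric on this bundle with fibre $g_T$ and base $|d(s^{5/6})|^2$, a cone of angle $5\pi/3$, and put $r=|s|^{5/6}$. There is a complete Ricci-flat metric $g$ on the surface which, after a fibrewise translation of the end, satisfies $|\nabla^k(g-g_0)|=O(r^{-k-\alpha})$ for some $\alpha>0$.

\item[(D)] \emph{Bryant's soliton} (\cite[Chapter 1]{CC}). On $\R^4$ there is a rotationally symmetric weighted metric with $\Ric_V=0$ whose distance spheres are convex and have radii tending to infinity, and for which the radial derivative of $V$ tends to a negative constant.
\end{itemize}

We also need three formulas, which are verified in Appendix 1.

\emph{Time change.} In dimension $n$, the weighted metric $g'=e^{2u}g$, $m'=e^{2u}m$ has Bakry--\'Emery tensor
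\begin{equation}\label{time}
\Ric'=\Ric_V-(Lu)\,g-(n-2)\,du\otimes du-du\otimes dV-dV\otimes du .
\end{equation}
On a boundary component where $u$ is constant, $\II$ increases by $\nu(u)g$ and $H$ by $\nu(u)$, once the constant scale factor has been undone.

\emph{Shrinking orbits.} Let $Z$ be a Killing field preserving $m$, and let $\eta=c\,e^{-2w}$ with a constant $c>0$ and $Zw=0$. Then $L'=L+\eta Z^2$ is the Laplacian of the measure $m$ and the metric with inverse $g^{-1}+\eta\,Z\otimes Z$, and
\begin{equation}\label{cheeger}
\Gamma_2'(h)\ge\Gamma_2(h)-\langle\nabla w,\nabla h\rangle^2-\eta\,(Lw)(Zh)^2+2\eta\,|\nabla(Zh)-(Zh)\nabla w|^2 .
\end{equation}
In particular, for constant $\eta$ the condition $\Ric_V\ge0$ is preserved at each point.

\emph{Flat slices.} If $g=dt^2+\sum_ie^{2w_i(t)}dx_i^2$ and $m=\mu(t)\,dt\,dx$, then $\Ric_V$ is diagonal with eigenvalues
\begin{equation}\label{slices}
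-(\log\mu)''-\sum_i(w_i')^2\qquad\text{and}\qquad-(\mu w_i')'/\mu .
\end{equation}
With respect to $\partial_t$, the slices have principal curvatures $w_i'$ and $H=\mu'/\mu$.

\bigskip

We realize K3 as the elliptic surface $X\to\CP^1$ with equation
\[
x_2^2=x_1^3+t^5(t^2-1).
\]
The following facts are standard, see \cite{BHPV,GS}. There is a zero section. The fibres over $\pm1$ are cusps, modelled on the fibre over $s=0$ in (C), and those over $0$ and $\infty$ have type $II^*$. Away from these four fibres, $X$ is a $T$-bundle with locally constant transition maps in $\Z_6$. Let $X_0,X_{\pm1},X_\infty$ be the preimages of small discs around the four points. Each of $X_0$ and $X_\infty$ is the minimal resolution of
\[
(D\times T)/\Z_6,\qquad (z,y)\mapsto(\zeta z,\zeta^{-1}y),
\]
where $D\subset\C$ is a disc. This orbifold has three singular points, with groups $\Z_6,\Z_3,\Z_2\subset SU(2)$.

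The manifold $X_\infty$ is the plumbing on the affine $E_8$ graph. The zero section meets it in a normal disc to the last sphere of the long arm, and removing a tubular neighbourhood of this disc leaves the $E_8$ plumbing. Consequently
\begin{equation}\label{decomp}
X=W\cup(\text{$2$-handle})\cup(E_8\text{ plumbing}),\qquad W:=X\setminus\operatorname{int}X_\infty ,
\end{equation}
where the handle is attached along the zero section of $\partial W$.

A boundary component will be called \emph{flat of type $(\gamma,\delta)$} if it is one of these $T$-bundles over a circle $\theta\in\R/2\pi\Z$, its metric is $\gamma^2d\theta^2+\delta^2g_T$, and $V$ is constant on it.

After two general gluing lemmas, the proof proceeds in three stages.
\begin{itemize}
\item The manifold $X_0$ carries $\Ric_V>0$ with flat convex boundary and $H>0$.
\item A convex potential on the base carries this structure past the two cusp fibres, while the tori are very small. The boundary stays convex and $H$ becomes negative, but $\gamma H>-2$.
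\item This inequality allows us to enlarge the tori and attach the $2$-handle. The remaining boundary is spherical and can be closed off whatever the value of $H$.
\end{itemize}

\begin{lemma}\label{glue}
Let $M$ be assembled, in the pattern of a tree, from finitely many pieces along fitting boundary components. Suppose that $\Ric_V>0$ at some point. Then $M$ has a weighted metric with $\Ric_V>0$ everywhere. On each component of $\partial M$, after a constant rescaling, the induced metric is unchanged, the potential is unchanged up to a constant, and $\II$ and $H$ have strictly increased.
\end{lemma}

\begin{proof}
{\bf (i)} Let $P$ be a piece. We treat two cases together.
\begin{itemize}
\item[(a)] $\Ric_V>0$ somewhere in $P$. Choose $\chi\ge0$, not identically zero, with compact support in the interior of that region. Solve $\Delta\psi_1=\chi$ with $\psi_1=0$ on $\partial P$.
\item[(b)] A boundary component $S$ is singled out. Put $\chi=0$, and let $\psi_1$ be harmonic, equal to $0$ on $S$ and to $1$ on $\partial P\setminus S$.
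\end{itemize}
By Hopf's lemma, $\nu(\psi_1)>0$ on $\partial P$ in case (a) and on $\partial P\setminus S$ in case (b). Solve $\Delta\psi_2=-1$ with zero boundary values. For large $C$, the function $\psi=C\psi_1+\psi_2$ has positive normal derivative on the same components. Put $u=1-e^{-A\psi}$. For large $A$ we have, outside the support of $\chi$,
\begin{equation}\label{super}
\Delta u+3|\nabla V||\nabla u|=Ae^{-A\psi}\big(-1-A|\nabla\psi|^2+3|\nabla V||\nabla\psi|\big)<0 .
\end{equation}
By \eqref{time}, for all small $\eps>0$ the time change by $\eps u$ has positive curvature there. On the support of $\chi$ it has positive curvature by continuity. It increases $\II$ and $H$ on every boundary component other than $S$. On $S$ it preserves the induced metric and potential and changes $\II$ and $H$ by $O(\eps)$.

{\bf (ii)} Apply case (a) to a piece containing a point of positive curvature. It then fits strictly to its neighbours. Apply case (b) to each neighbour, with $S$ the common boundary and $\eps$ so small that the fit persists, and rescale the pieces beyond it accordingly. Continue along the tree. In the end all pieces have $\Ric_V>0$ and fit, so (A) applies at every interface.
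\end{proof}

\begin{lemma}\label{resolve}
Let $M$ be a compact weighted four-dimensional orbifold with $\Ric_V>0$, and let $p$ be an isolated singular point with group $G\subset SU(2)$. Then the minimal resolution of $M$ at $p$ has a weighted metric with $\Ric_V>0$. The statement of Lemma \ref{glue} about $\partial M$ holds as well.
\end{lemma}

\begin{proof}
In normal coordinates $x$ at $p$, the metric and the potential agree with their values at $p$ up to $O(|x|^2)$, since $G$ fixes no nonzero vector. Make the time change by $u=-\eps\chi|x|$, where $\chi$ is a cutoff equal to $1$ near $p$ and $\eps>0$ is small and fixed. By \eqref{time} the curvature stays positive, and it is at least $2\eps/|x|$ near $p$.

Remove $\{|x|<\sigma\}$ and rescale so that the new boundary has radius one. On the adjacent annulus $\{\sigma\le|x|\le2\sigma\}$ the curvature is now at least $\eps\sigma/2$. On the new boundary,
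\[
\II=-(1-\eps\sigma)g+O(\sigma^2),\qquad H=-3+\eps\sigma+O(\sigma^2).
\]
The induced metric and potential are $O(\sigma^2)$-close in $C^2$ to the round metric and a constant. For small $\sigma$, a perturbation of size $O(\sigma^2)$ in the annulus therefore produces a boundary which fits strictly to the flat unit ball in $\C^2/G$, and keeps $\Ric_V>0$. By (B), after a further arbitrarily small perturbation it fits to a rescaled large ball in the ALE space. Apply Lemma \ref{glue}.
\end{proof}

\begin{lemma}\label{core}
The manifold $X_0$ has a weighted metric with $\Ric_V>0$ whose boundary is flat and satisfies $\II>0$ and $H>0$.
\end{lemma}

\begin{proof}
{\bf (i)} Let $Z$ be the field generating the rotation of the first coordinate of $\C^2/\Z_2$. It lifts to a Killing field of the Eguchi--Hanson space. In the chart $(z^2,y/z)$ it has weights $(2,-1)$, so it has a zero $o$ at which $\nabla Z$ is invertible. At $o$ we have $|\nabla(Zh)|=|\nabla_{\nabla h}Z|$. By \eqref{cheeger}, the operator $\Delta+Z^2$ has positive curvature at $o$, hence on the closure of a small ball $U$ around $o$.

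Choose a nonzero $Z$-invariant function $\chi\ge0$ with compact support in $U$. Let $v<0$ be the solution of $\Delta v=\chi$ which vanishes at infinity. It is $Z$-invariant, and after normalizing $\chi$ we have $v=-\rho^{-2}+o(\rho^{-2})$, with the corresponding estimates for derivatives \cite[Section 8.3]{Jo}.

{\bf (ii)} Give $(D\times T)/\Z_6$ a flat metric, so large that the ball of radius $5$ around the $\Z_2$-point is a ball in $\C^2/\Z_2$. The field $Z$ extends to the whole orbifold as the rotation of $D$. Let $g_\eps$ be the Eguchi--Hanson metric scaled down by the factor $\eps$. Let $U_\eps$ be the image of $U$, and put $v_\eps(x)=\eps^{-2}v(x/\eps)$.

Interpolate $Z$-invariantly between $(g_\eps,v_\eps)$ on $\{\rho\le2\}$ and the flat metric with the function $-\rho^{-2}$ on $\{\rho\ge3\}$. Call the result $(\hat g,\hat v)$. The Ricci tensor of $\hat g$ is supported in $\{2\le\rho\le3\}$ and is $O(\eps^4)$. On this annulus $\hat v\to-\rho^{-2}$ smoothly as $\eps\to0$.

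Let $\Phi$ be smooth, concave and nondecreasing, with $\Phi(s)=s$ for $s\le-1$, with $\Phi''<0$ on $(-1,-\frac1{16})$, and constant for $s\ge-\frac1{16}$. Put
\[
\varphi=1+C\eps^4\Phi(\hat v),
\]
extended as a constant outside $\{\rho\le4\}$. Then $\varphi=1+O(\eps^2)$. Outside $U_\eps$ and the annulus, $\hat v$ is harmonic, so $\Delta\varphi\le0$. On the annulus, $\Delta\varphi\le-cC\eps^4$ for small $\eps$, with $c>0$ independent of $C$.

By \eqref{time}, the time change with $e^{2u}=\varphi$ has curvature at least $\Ric-\frac{\Delta\varphi}{2\varphi}\hat g$. For $C$ large and then $\eps$ small, this is nonnegative outside $U_\eps$.

{\bf (iii)} Add $\eps^{-2}Z^2$ to the resulting Laplacian. By \eqref{cheeger} the curvature remains nonnegative outside $U_\eps$. After scaling up by $1/\eps$, the operator on $U_\eps$ converges smoothly to $\Delta+Z^2$ on $U$. So for small $\eps$ the curvature is positive on $U_\eps$.

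Near the boundary, the level sets of $|z|$ are flat and equidistant. Their fibres have constant size, their base circles grow with $|z|$, and their weighted area is proportional to $|z|$. Thus $\II\ge0$ and $H>0$. Apply Lemma \ref{glue}, and then Lemma \ref{resolve} at the two remaining singular points.
\end{proof}

The next lemma contains the one numerical inequality on which the construction depends. For a boundary circle of a surface, $k$ denotes the geodesic curvature with respect to the outer normal and $2\pi\gamma$ the length.

\begin{lemma}\label{base}
There is a weighted sphere with four holes $\Sigma$, with $\Ric_V\ge0$, such that $V$, $k$ and $H$ are constant on each of the boundary circles $S_0,S_{\pm1},S_\infty$, and
\begin{align*}
&k=-\tfrac{20}{19},\quad H>\tfrac98&&\text{on }S_0,\\
&k=H>-\tfrac5{6\gamma}&&\text{on }S_{\pm1},\\
&k=0,\quad \gamma H>-2&&\text{on }S_\infty .
\end{align*}
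\end{lemma}

\begin{proof}
{\bf (i)} Let $a$ be slightly larger than $\pi/6$. On the flat cone of total angle $4a$, with polar coordinates $r>0$ and $\alpha\in\R/4a\Z$, put
\[
\ell=r\cos\big(\operatorname{dist}(\alpha,2a\Z)\big).
\]
Locally $\ell$ is a maximum of linear functions. The set $\{\ell\le3/2\}$ is a polygon with two sides, of total length $6\tan a$. Its two vertices lie at $r=3/(2\cos a)$ and have interior angle $\pi-2a$.

Attach a flat half-cylinder along the boundary of the polygon, and extend $\ell$ to it as $3/2$ plus the height. Away from the apex, the resulting surface is flat except for two cone points $p_\pm$ of angle $2\pi-2a<5\pi/3$. The function $\ell$ is linear across the sides, hence locally convex on the flat part. Define
\[
V_0=\max\big\{\tfrac{11}5(r-1),\ \tfrac{10}3(\ell-1)\big\}\ \text{ on the polygon},\qquad V_0=\tfrac{10}3(\ell-1)\ \text{ on the cylinder}.
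\]
Since $\ell\le r$, the first entry of the maximum is the larger one where $r<1$.

For $a=\pi/6$, the first entry is at most $\frac{11}5(\sqrt3-1)$ on the boundary of the polygon. This is less than $\frac53$, the value of the second entry there. Moreover the cylinder has radius $\gamma=\sqrt3/\pi<3/5$. Fix $a>\pi/6$ so that both strict inequalities persist. Then $V_0$ is Lipschitz, and locally convex on the flat part.

Let $S_0=\{r=19/20\}$, and let $S_\infty$ be the cross-section of the cylinder at height one. On $S_0$ we have $k=-\frac{20}{19}$ and $H=\frac{11}5-\frac{20}{19}>\frac98$. On $S_\infty$ we have $k=0$ and $\gamma H=-\frac{10}3\gamma>-2$.

{\bf (ii)} Let $\rho$ be the distance to $\{p_+,p_-\}$ and let $\sigma>0$ be small. Let $\Sigma$ be the part of the surface between $S_0$ and $S_\infty$ where $\rho\ge\sigma/4$. On $\Sigma$, convolve $V_0$ in flat charts with a radial mollifier of radius $\sigma/100$. The result is smooth and convex. It is unchanged near $S_\infty$, and near $S_0$ it is radial with derivative $\frac{11}5+o(1)$.

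Using a cutoff in $\{\sigma/4\le\rho\le\sigma/2\}$, make this function equal to $V_0(p_\pm)$ near the two small circles $S_{\pm1}$. We obtain a smooth function $V$ with $|\nabla V|\le C$. It is convex where $\rho\ge\sigma/2$ and satisfies $|\Hess V|\le C/\sigma$ elsewhere, with $C$ independent of $\sigma$.

Put $u_0(s)=-e^{-10/(1-s)}$ for $s<1$ and $u_0(s)=0$ for $s\ge1$. On $[\frac14,1)$ we have $u_0'>0$ and $u_0''+u_0'/s\le-4u_0'$. Make the time change by $u=\kappa u_0(\rho/\sigma)$. Here $\kappa>0$ is fixed so small that
\[
(2\pi-2a)\big(1+\tfrac\kappa4u_0'(\tfrac14)\big)<\tfrac{5\pi}3 .
\]
The left side is the value of $-2\pi\gamma k$ on $S_{\pm1}$ after the time change, so the condition on these circles holds.

Finally $\Delta u\le-4|\nabla u|/\sigma$. By \eqref{time} with $n=2$, the new curvature is at least $\Hess V+\sigma^{-1}|\nabla u|\,g$ for small $\sigma$. Where $\rho\le\sigma/2$, the second term is at least $c\,\sigma^{-2}$ with $c>0$ independent of $\sigma$. Hence the curvature is nonnegative for small $\sigma$.
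\end{proof}

\begin{lemma}\label{middle}
The manifold $W=X\setminus\operatorname{int}X_\infty$ has a weighted metric with $\Ric_V>0$ whose boundary is flat of type $(1,\delta)$ for some $\delta>0$ and satisfies $\II>0$ and $H>-2$.
\end{lemma}

\begin{proof}
{\bf (i)} Identify $\CP^1$ minus the four discs with $\Sigma$, with constant speed on the boundary circles. Let $E_\delta$ be the part of $X$ over it, with the metric which is locally the product of $\Sigma$ and $(T,\delta^2g_T)$, and with the potential of $\Sigma$. This is a piece, and its local geometry does not depend on $\delta$.

Apply step (i)(b) of the proof of Lemma \ref{glue} to $\Sigma$ with $S=S_0$, and pull the function $u$ back to $E_\delta$. Inequality \eqref{super} holds on $E_\delta$. We can thus fix a small $\eps$, \emph{independently of $\delta$}, such that the time change by $\eps u$ has the following properties, all with margins independent of $\delta$.
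\begin{itemize}
\item $\Ric_V>0$ on $E_\delta$.
\item Over $S_0$ we have $H>\frac{10}9$. The principal curvatures exceed $-\frac{49}{45}$ in the circle direction and $-\frac19$ in the fibre directions.
\item Over $S_{\pm1}$ the boundary fits strictly to a rescaled copy of the region $\{r\le r_\delta\}$ in the flat model $g_0$ of (C), where $r_\delta$ is a constant multiple of $1/\delta$.
\item Over $S_\infty$ we have $\II>0$ and $\gamma H>-2$.
\end{itemize}
For the third property, note that the boundary of the model has $H=5/(6\gamma)$ and principal curvatures $5/(6\gamma),0,0$.

{\bf (ii)} Give $X_{\pm1}$ the rescaled Ricci-flat metric of the region $\{r\le r_\delta\}$ in (C), with $V=0$. The translation occurring in (C) does not affect the topology. Indeed, $1-\zeta$ is a unit of $\Z[\zeta]$, so all sections of the boundary $T$-bundle are homotopic.

As $\delta\to0$, the induced metric on $\partial X_{\pm1}$ differs from that of the flat model by $o(1)$ in $C^2$, and $\II$ and $H$ differ by $o(1)$. The norms here are taken with respect to the flat model. Extend the difference of the induced metrics to a fixed collar in $E_\delta$ by a cutoff, and add it to the metric. By the uniformity in (i), for all small $\delta$ the perturbed $E_\delta$ still has $\Ric_V>0$ and fits to $X_{\pm1}$.

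{\bf (iii)} It remains to join $X_0$ to the boundary over $S_0$, which is flat of type $(\gamma_0,\delta)$, say. Put $p=\frac{49}{50}$, $q=\frac1{10}$ and $s_1=\frac9{10}$. On $[s_1,s_2]\times\partial X_0$ consider
\[
g=ds^2+\gamma_0^2(s_1/s)^{2p}d\theta^2+\delta^2(s_1/s)^{2q}g_T,\qquad m=s\,ds\,d\theta\,d\mathrm{vol}_T .
\]
Since $p^2+2q^2<1$, formula \eqref{slices} shows that this is a piece. At $s=s_1$ it has $H=-\frac{10}9$ and principal curvatures $\frac{49}{45},\frac19,\frac19$. It therefore fits to $E_\delta$. At $s=s_2$ it has $H=1/s_2>0$ and $\II\ge-g/s_2$.

The ratio of fibre size to circle radius at $s_2$ is $(\delta/\gamma_0)(s_2/s_1)^{p-q}$. Choose $s_2$ so that this equals the corresponding ratio for the metric of Lemma \ref{core}. Then $s_2\to\infty$ as $\delta\to0$. Rescale $X_0$ so that the two boundaries become isometric. The scale factor is a constant times $s_2^{-p}$, so $\partial X_0$ has $\II\ge c\,s_2^p\,g$ and $H>0$. Thus the boundaries fit for small $\delta$.

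Apply Lemma \ref{glue} to the five pieces, and rescale so that $\gamma=1$ on the remaining boundary.
\end{proof}

\begin{lemma}\label{handle}
Let $W'$ be obtained from $W$ by attaching a $2$-handle along the zero section of $\partial W$, with any framing. Then $W'$ has a weighted metric with $\Ric_V>0$ and $\II>0$.
\end{lemma}

\begin{proof}
{\bf (i)} Give $W$ the metric of Lemma \ref{middle}. Its boundary is
\[
F=(\R\times T)\big/\big((\theta,y)\sim(\theta+2\pi,\omega y)\big),\qquad\omega=\zeta^{\pm1}.
\]
Let $J$ generate the rotations of the coordinate $y$ near $0$. For each real $q$ with $e^{2\pi iq}=\omega$, the coordinates $(\theta,e^{-iq\theta}y)$ trivialize a neighbourhood of the zero section, and every framing arises in this way. Fix the $q$ of the given framing. The circles to be filled in by the handle are the orbits of
\[
\Theta=\partial_\theta+qJ .
\]
Choose $0<\lambda_1<\lambda_2<\lambda_3<2$ with $H\ge-\lambda_1$ on $F$, and $\beta\in(0,1)$ with $\lambda_3<2\sqrt{1-\beta}$. The construction depends on a large parameter $R$. We put
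\[
\Lambda=R^{1/4},\qquad\sigma=R^{-3/4},\qquad\phi(y)=\sqrt{|y|^2+\sigma^2}.
\]
All implied constants below are independent of $R$.

{\bf (ii)} \emph{A convex domain with a cylindrical end.} Choose a $\Z_6$-invariant metric $h_1$ on $T$ for which a small round disc $D_0$ about $0$ is rotationally symmetric and isometric to a cap of radius $3\pi/4$ in the unit sphere. Choose $\eps_0>0$ with $\eps_0g_T\le h_1$. Let $h_r$, $r\ge\frac12$, be a smooth nondecreasing family of convex combinations of these two metrics, equal to $\eps_0g_T$ near $r=\frac12$ and to $h_1$ for $r\ge1$.

On $[\frac12,\infty)\times T$ take the metric $dr^2+r^2h_r$. The function $r$ is convex, and $\Hess(r^2/2)$ is at least the metric. The subset $[1,\infty)\times D_0$ is isometric to
\[
\mathcal C=\{x=(z,y)\in\R\times\C:\ |x|\ge1,\ z>-|x|/\sqrt2\},\qquad r=|x|.
\]
From now on $y$ denotes this Euclidean coordinate, which $J$ rotates as before.

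Take a smooth convex function $f$ with $f(z)=z^2$ for $z\le-1$ and $f(z)=0$ for $z\ge1$. Consider the hypersurface given by $|y|^2+f(z)=9$ in $\mathcal C$ and by $r=3$ elsewhere. It is smooth and convex. Let $Y$ be the region between it and $\{r=\frac12\}$. The part of $Y$ where $z\ge1$ is the flat solid cylinder $\{|y|\le3\}$.

On this cylinder, let $\psi$ be a regularized maximum of the convex functions $\lambda_2r$ and $\lambda_3z+\phi(y)-10$, equal to the maximum where they differ by at least one. It equals the first function for $z\le2$, and we extend it by $\lambda_2r$ to the rest of $Y$. It equals the second function for $z\ge z_0$, with $z_0$ independent of $R$. Give $Y$ the potential
\[
V=R\psi+\Lambda r^2/2 .
\]
As $\psi$ is convex and $Y$ has bounded curvature, $\Ric_V\ge\Lambda/2$ for large $R$. For $z\ge z_0$ we have
\[
V=R\big(\lambda_3z+\phi(y)-10\big)+\tfrac\Lambda2\big(z^2+|y|^2\big).
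\]
The Hessian of $\phi$ is nonnegative and has angular eigenvalue $1/\phi$. Hence, in this region,
\begin{equation}\label{hess}
\Gamma_2(h)\ge\Lambda|\nabla h|^2+\frac{R\,(Jh)^2}{\phi\,|y|^2}.
\end{equation}

{\bf (iii)} \emph{Shrinking the orbits of $J$.} At scale $R$ the orbits of $\Theta$ in the cylinder would be too long to be filled in, so we first make the orbits of $J$ short.

Choose $z_0+1<z_1<z_2=O(\log R)$ and a smooth function $v(z)\le\frac1{10}\log R$ with $|v'|,|v''|\le1$ such that
\[
v=\tfrac1{10}\log R\ \text{ on }[z_0,z_0+1],\qquad v=-25\ \text{ near }z_1,\qquad v=2\ \text{ for }z\ge z_2 .
\]
Let $\Phi$ be smooth, concave and nondecreasing, with $\Phi(s)=s$ for $s\le1$ and $\Phi(s)=2$ for $s\ge3$. Put $\xi=8\phi(y)+v(z)$ and
\[
w=e^\xi\ \ (z_0\le z\le z_1),\qquad w=\Phi(e^\xi)\ \ (z\ge z_1),\qquad\eta=\frac{q^2}\beta R^2e^{4-2w}.
\]
The two definitions of $w$ agree near $z_1$, because $\xi<0$ there. The function $w$ is nondecreasing in $|y|$, equals $2$ for $z\ge z_2$, and satisfies $|\nabla w|=O(R^{1/10})$.

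For $z\le z_2$ we have $\Delta\xi+|\nabla\xi|^2=O(R^{3/4})$ and
\[
\langle\nabla V,\nabla\xi\rangle\ge R\big(8|\nabla\phi|^2-2\big)-\Lambda z_2 .
\]
Where $|y|\ge\sigma$ we have $|\nabla\phi|^2\ge\frac12$. So for large $R$ we get $Le^\xi\le0$ there, and $Le^\xi\le3Re^\xi$ where $|y|\le\sigma$. Since $\Phi$ is concave and $0\le s\Phi'(s)\le\Phi(s)$, the same two inequalities hold for $w$. Therefore
\[
\eta\,Lw\le0\quad(|y|\ge\sigma),\qquad\eta\,Lw\le O(R^3)\quad(|y|\le\sigma).
\]
For $|y|\le\sigma$, the coefficient of $(Jh)^2$ in \eqref{hess} is at least $R^{13/4}/2$. Moreover $|\nabla w|^2=o(\Lambda)$. By \eqref{cheeger} and \eqref{hess}, the operator $L+\eta J^2$ has nonnegative curvature on $\{z\ge z_0\}$ for large $R$.

On $\{z_0\le z\le z_0+1\}$ we have $w\ge R^{1/10}$. There $\eta$ and its first two derivatives decay faster than any power of $R$, while the first two derivatives of $V$ grow at most polynomially. Multiplying $\eta$ by a cutoff in $z$ which vanishes near $z_0$ thus yields a curvature within $o(1)$ of the original one, which is at least $\Lambda/2$.

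With this cutoff, $L_Y:=L+\eta J^2$ is defined on all of $Y$, is $\Z_6$-invariant and has nonnegative curvature. The outer boundary is still convex, because $\eta$ is nonincreasing in $|y|$.

{\bf (iv)} \emph{Filling in the orbits of $\Theta$.} On the mapping torus of $\omega:Y\to Y$ consider the operator $R^{-2}L_Y+\partial_\theta^2$. Locally this is the product of a rescaled $Y$ with a line, so it has nonnegative curvature and convex outer boundary.

For $z\ge z_2$ we have $R^{-2}\eta=q^2/\beta$, and
\[
(\Theta-qJ)^2+\tfrac{q^2}\beta J^2=(1-\beta)\Theta^2+\beta\big(\Theta-\tfrac q\beta J\big)^2+q^2J^2 .
\]
In the coordinates of (i), and with $s=Rz$, the operator in this region is therefore
\begin{equation}\label{split}
\big[\partial_s^2-U'(s)\partial_s+(1-\beta)\Theta^2\big]+R^{-2}L_D+\beta\big(\Theta-\tfrac q\beta J\big)^2+q^2J^2 .
\end{equation}
Here $L_D$ belongs to the flat disc $D=\{|y|\le3\}$ with the convex potential $R\phi+\Lambda|y|^2/2$. The bracket describes a flat cylinder of radius $\gamma_1=(1-\beta)^{-1/2}$ with a convex potential $U$. We have $U'(Rz_2)=\lambda_3+o(1)$, so
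\begin{equation}\label{two}
\gamma_1\,U'(Rz_2)<2\qquad\text{for large }R.
\end{equation}

We cap off this cylinder with a modified cigar soliton. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,t_0]$ and to $0$ beyond $t_0+1$. Solve
\[
b'=\chi e^{Q},\qquad Q'=-b,\qquad b(0)=Q(0)=0 .
\]
For $t\le t_0$ the solution has $b=\sqrt2\tanh(t/\sqrt2)$. So $dt^2+b^2d\theta^2$ with the potential $Q$ is a smooth weighted plane. Both eigenvalues of its Bakry--\'Emery tensor equal
\[
-b''/b-b'=-\chi'e^Q/b\ge0 .
\]
Its end is a flat cylinder of radius $b_\infty\ge b(t_0)$, on which $Q$ increases towards the tip with slope $b_\infty$. The product of radius and slope is invariant under scaling and is at least $2-o(1)$ as $t_0\to\infty$.

By \eqref{two} we can choose $t_0$ and rescale so that the radius is $\gamma_1$ and the slope exceeds $U'(Rz_2)$. Beyond $Rz_2$, replace $U$ by a convex function which is eventually linear with this slope, and attach the cap. We obtain a rotationally symmetric weighted surface $N$ with nonnegative curvature and rotation field $\Theta$.

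Replace the bracket in \eqref{split} by the Laplacian of $N$. The result is a smooth operator on $N\times D$. It arises from the product by adding two constant multiples of squares of commuting Killing fields. By \eqref{cheeger} its curvature is nonnegative. The boundary $N\times\partial D$ is convex, since the inverse metric of the equidistant slices $\{|y|=\text{const}\}$ is nonincreasing in $|y|$.

We have constructed a piece $P$. The region $Y\cap\{z\le z_2\}$, which includes all of $Y$ outside the cylinder, lies under a $\Z_6$-invariant radial graph over $T$. Hence $P$ is diffeomorphic to $F\times[0,1]$ with the prescribed $2$-handle attached. Its outer boundary is convex. Its inner boundary $\{r=\frac12\}$ is flat of type $(1,R\sqrt{\eps_0}/2)$, has principal curvatures $0,-\frac2R,-\frac2R$, and has
\[
H=\lambda_2+(\Lambda/2-4)/R\ge\lambda_2 .
\]

{\bf (v)} \emph{Enlarging the fibres.} Put $\kappa=2/R$, and define $t_1$ by $\delta e^{\kappa t_1}=R\sqrt{\eps_0}/2$. On $[0,t_1]\times F$ take
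\[
g=dt^2+d\theta^2+\delta^2e^{2\kappa t}g_T,\qquad m=e^{-\lambda_1t-\kappa^2t^2}\,dt\,d\theta\,d\mathrm{vol}_T .
\]
By \eqref{slices} this is a piece. At $t=0$ it has $H=\lambda_1$ and principal curvatures $0,-\kappa,-\kappa$. As $\partial W$ is strictly convex, it fits to $W$ for large $R$. At $t=t_1$ its principal curvatures are $0,\kappa,\kappa$, and
\[
H=-\lambda_1-2\kappa^2t_1=-\lambda_1-O(R^{-1}\log R)\ge-\lambda_2 .
\]
So it also fits to $P$. Lemma \ref{glue} completes the proof.
\end{proof}

\begin{lemma}\label{close}
Let $W'$ be a compact weighted four-manifold with $\Ric_V>0$ and $\II>0$. For any diffeomorphism $\partial W'\cong S^3/G$ with $G\subset SU(2)$, the orbifold $W'\cup B^4/G$ has a weighted metric with $\Ric_V>0$.
\end{lemma}

\begin{proof}
Let $h_0$ and $V_0$ be the induced metric and potential on $\partial W'$, and let $h_1>h_0$ be a large round metric. Choose a smooth function $c$ on $[0,1]$ with $c(0)=0$, $c(1)=1$, $c'>0$ and $\frac12c'(0)(h_1-h_0)\le\II$. On $[0,1]\times\partial W'$ put
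\[
g=dr^2+h_0+c(r)(h_1-h_0),\qquad V=(1-r)V_0+n\,(r+r^2).
\]
The function $r+r^2$ has positive definite Hessian. So for large $n$ this is a piece, and it fits to $W'$ at $r=0$. At $r=1$ the boundary is round and convex, $V$ is constant, and $H\ge-\lambda$ for some $\lambda$.

Take a large ball in Bryant's soliton (D), divide by $G$, and rescale it so that its boundary has the metric $h_1$. This boundary is convex, and its weighted mean curvature tends to infinity with the size of the ball. Thus a large enough ball fits at $r=1$. Apply Lemma \ref{glue}.
\end{proof}

\begin{proof}[Proof of the Theorem]
Apply Lemma \ref{handle} to the $2$-handle in \eqref{decomp}. The complement of $W'$ in $X$ is the $E_8$ plumbing, which is the minimal resolution of $B^4/G$ for the binary icosahedral group $G$. Use the resulting identification $\partial W'\cong S^3/G$ in Lemma \ref{close}, and resolve the singular point by Lemma \ref{resolve}. This gives a smooth weighted metric with $\Ric_V>0$ on $X$.
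\end{proof}

\section*{Appendix 1}

We verify the three formulas. For \eqref{time}, the new potential is $V'=V+(n-2)u$. The formula is the sum of the standard identities
\begin{align*}
\Ric_{g'}&=\Ric_g-(n-2)(\Hess u-du\otimes du)-\big(\Delta u+(n-2)|\nabla u|^2\big)g,\\
\Hess_{g'}V'&=\Hess V'-du\otimes dV'-dV'\otimes du+\langle\nabla u,\nabla V'\rangle g .
\end{align*}
On a hypersurface, lengths and the weighted area element are both multiplied by $e^u$. This gives the statements on $\II$ and $H$.

For \eqref{cheeger}, note that $Z$ commutes with $L$ and that $Z|\nabla h|^2=2\langle\nabla h,\nabla Zh\rangle$. Expanding the definition of $\Gamma_2'$ gives
\begin{align*}
\Gamma_2'(h)=\Gamma_2(h)&+\tfrac12(L\eta)(Zh)^2+2(Zh)\langle\nabla\eta,\nabla Zh\rangle+2\eta|\nabla Zh|^2\\
&-(Z^2h)\langle\nabla\eta,\nabla h\rangle+\eta^2(Z^2h)^2 .
\end{align*}
Insert $\nabla\eta=-2\eta\nabla w$ and $\frac12L\eta=\eta(2|\nabla w|^2-Lw)$. The result is the right side of \eqref{cheeger} plus $\big(\eta Z^2h+\langle\nabla w,\nabla h\rangle\big)^2$.

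For \eqref{slices}, the potential is $V=\sum_iw_i-\log\mu$. The Ricci tensor has eigenvalues $-\sum_i\big(w_i''+(w_i')^2\big)$ and $-w_i''-w_i'\sum_jw_j'$. The corresponding eigenvalues of $\Hess V$ are $V''$ and $V'w_i'$.

\section*{Appendix 2}

The following observation is not needed for the Theorem. It explains the constant $2$ in Lemmas \ref{base} and \ref{middle}.

\begin{proposition*}
Every compact weighted surface $\Sigma$ with $\Ric_V\ge0$ satisfies
\[
\int_{\partial\Sigma}(k+H)\,ds\le4\pi\chi(\Sigma).
\]
\end{proposition*}

\begin{proof}
Integrate $0\le\operatorname{tr}\Ric_V=\mathrm{scal}+\Delta V$ against the unweighted area, and use the Gauss--Bonnet and divergence theorems.
\end{proof}

For a disc with geodesic boundary and constant $H$ this reads $\gamma H\le2$. So the caps in the proof of Lemma \ref{handle} are asymptotically optimal.

Now suppose that $\Sigma$ satisfies the conditions of Lemma \ref{base} on $S_0$ and on $j$ small circles instead of two, and that $k=0$ on $S_\infty$. The proposition then gives $-\gamma H\ge j/3$ on $S_\infty$. An elliptic surface $E(n)$ with two fibres of type $II^*$ and otherwise only cusps has $j=6n-10$. For $K3=E(2)$ the lower bound is $2/3$, and Lemma \ref{base} achieves a value below $2$. For $n\ge3$ the lower bound already exceeds $2$. This limits the present construction. It is not an obstruction to $\Ric_V>0$ on those surfaces.

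\end{document}
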